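\documentclass[12pt, a4paper]{amsart}

\usepackage{a4wide}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Seq}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Res}{Res}

\title{Frame set for rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the frame set of an arbitrary nonzero rational function $g\in L^2(\R)$ contains the whole region $\alpha\beta<1$, except for a locally finite family of explicit curves. For irrational $\alpha\beta<1$ the Gabor system fails to be a frame if and only if a nontrivial finite combination of shifts of $\hat g$ by multiples of $1/\alpha$ vanishes on a progression with step $\beta$. In addition, we describe the frame set in the region $\alpha\beta<1$ for all rational functions of degree two, and we find the sharp density which guarantees the frame property for irregular time shifts of the Poisson kernel.
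\end{abstract}

\maketitle

\section{Introduction}

Time-frequency analysis looks for stable expansions of an arbitrary $f\in L^2(\R)$ over translations and modulations of a single function $g$, called the window.

\begin{definition}
For $g\in L^2(\R)$ and $\alpha,\beta>0$ put $g_{l,n}(t)=e^{2\pi i\beta lt}g(t-\alpha n)$. The Gabor system $\G(g;\alpha,\beta)=\{g_{l,n}\}_{l,n\in\Z}$ is a \emph{frame} if for some $A_1,A_2>0$
$$A_1\|f\|_2^2\leq\sum_{l,n}|(f,g_{l,n})|^2\leq A_2\|f\|_2^2,\qquad f\in L^2(\R).$$
The \emph{frame set} $\F_g$ consists of all pairs $(\alpha,\beta)$ for which this holds.
\end{definition}

\subsection{Gabor frames}
There are no frames with $\alpha\beta>1$, and for $\alpha\beta=1$ the question is decided by the Zak transform, see \cite{Gro}. The difficult part of the problem is the region
$$\Pi=\{(\alpha,\beta):\ \alpha,\beta>0,\ \alpha\beta<1\}.$$
The inclusion $\Pi\subset\F_g$ is known for the Gaussian \cite{L,S,SW}, for the one-sided and two-sided exponentials \cite{Jans2,Jans3}, and for continuous integrable totally positive functions \cite{GS,GRS,PGLST}. The first Hermite function fails exactly on the hyperbolas $\alpha\beta=(q-1)/q$, see \cite{FP}; for other products of a polynomial and the Gaussian see \cite{Lem}. The frame set of the sinc-function is very intricate \cite{DS}, while its imaginary shifts and some other sums of modulated Cauchy kernels have the largest frame set allowed by their spectrum \cite{BS1}.

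The study of rational windows was started by Belov, Kulikov and Lyubarskii \cite{BKL}. They proved that Herglotz functions generate frames for all $\alpha\beta\leq1$. They also obtained frames for all irrational $\alpha\beta<1$, assuming that the poles are in general position and that a certain exponential sum has no zeros on a half-line. On the other hand, they constructed rational windows which fail on lattices of arbitrarily large density. Frame regions and obstructions for particular rational functions were recently found by Ghosh \cite{Gh1,Gh2}. As far as we know, for a general rational function it was unknown even whether $\F_g$ is dense in $\Pi$.

\subsection{Rational windows}
We describe the structure of the frame set for all rational functions, with no assumptions on their poles or residues.

Let $g\in L^2(\R)$ be a nonzero rational function. Denote by $\mathcal W$ the set of its poles, by $n_w$ the multiplicity of a pole $w$, and by $N=\sum_w n_w$ the degree of $g$. For $N=1$ we get the Cauchy kernel, whose frame set is known \cite{Jans2}, so we always assume that $N\geq2$. Put $W=\max_{w\in\mathcal W}|w|$ and
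\begin{equation}\label{mdef}
m(\xi)=-2\pi i\sum_{w\in\mathcal W}\Res_{t=w}\,g(t)e^{-2\pi it\xi}.
\end{equation}
We use the Fourier transform $\hat g(\xi)=\int_\R g(t)e^{-2\pi it\xi}dt$. The exponential polynomial $m$ is the difference of the analytic continuations of $\hat g$ from the two half-lines.

\begin{theorem}\label{main}
Let $g\in L^2(\R)$ be a rational function of degree $N\geq 2$, let $\alpha\beta<1$, and put
$$Q=30\Bigl(1+\frac W\alpha\Bigr)\Bigl(\frac{6N^2}{1-\alpha\beta}\Bigr)^{N}.$$
Then $\G(g;\alpha,\beta)$ is a frame unless one of the following holds:
\begin{enumerate}
\item[(i)] $\alpha\beta$ is a fraction with denominator at most $Q$;
\item[(ii)] $d\beta(w-w')\in\Z$ for two distinct poles $w,w'$ and an integer $1\leq d\leq Q$;
\item[(iii)] $L/\alpha-J\beta=u-u'$, where $1\leq L\leq Q$ and $J\geq0$ are integers, and $u\in(0,\beta]$, $u'\in[-\beta,0)$ are zeros of $m$.
\end{enumerate}
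\end{theorem}

Only finitely many of these curves meet a given compact subset of $\Pi$. So, away from a few horizontal lines, the frame set of a rational function is geometrically simple.

\begin{corollary}\label{structure}
For every nonzero rational $g\in L^2(\R)$ the set $\F_g$ contains an open subset of $\Pi$ of full measure. If $K\subset\Pi$ is a compact rectangle, then outside finitely many lines $\beta=\mathrm{const}$ the set $K\setminus\F_g$ is a finite union of points and arcs. No lines are needed if the poles have pairwise different imaginary parts.
\end{corollary}

For irrational densities we identify the only possible obstruction.

\begin{theorem}\label{irr}
Let $g\in L^2(\R)$ be a rational function and let $\alpha\beta<1$ be irrational. Then $\G(g;\alpha,\beta)$ is not a frame if and only if there exist $x\in\R$ and numbers $c_0,\dots,c_L$, not all zero, such that
\begin{equation}\label{finite}
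\sum_{k=0}^{L}c_k\,\hat g\Bigl(x+j\beta-\frac k\alpha\Bigr)=0\quad\text{for all } j\in\Z.
\end{equation}
Here $\hat g(0)$ means either $\hat g(0+)$ in all equations or $\hat g(0-)$ in all equations. In particular, the system is a frame if $m$ has no zeros in $(0,\beta]$, and also if $m$ has no zeros in $[-\beta,0)$. The same statements hold for rational $\alpha\beta<1$ if neither \textup{(i)} nor \textup{(ii)} holds.
\end{theorem}

This removes both assumptions from the theorem of \cite{BKL} on irrational densities and extends it to rational densities with large denominators. For example, let $\hat g(\xi)=L_n(\xi)e^{-\xi/2}\chi_{\xi>0}$ be a Laguerre function. Then $g$ has one pole and $m$ has no negative zeros, so $\Pi\setminus\F_g$ lies in a locally finite union of rational hyperbolas.

None of the three families in Theorem \ref{main} can be omitted. Odd windows, such as $t/(t^2+1)^2$, fail on all hyperbolas $\alpha\beta=(q-1)/q$, see \cite{LN}; in particular $Q$ has to grow as $\alpha\beta\to1$. The other two families already appear in degree two, where we get a complete answer. In this case $m$ either has at most one real zero, or its real zeros form a progression $u_0+b\Z$, $b>0$.

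\begin{theorem}\label{two}
Let $g\in L^2(\R)$ be a rational function of degree two and let $\alpha\beta<1$. If $m$ has at most one real zero, then $\G(g;\alpha,\beta)$ is a frame. If the real zeros of $m$ form a progression $u_0+b\Z$, then it is not a frame if and only if $\beta\in b\Z$ or
$$\frac L\alpha-(L-1)\beta=u-u'$$
for an integer $L\geq1$ and zeros $u\in(0,\beta]$, $u'\in[-\beta,0)$ of $m$ with $(u,u')\neq(\beta,-\beta)$.
\end{theorem}

The case of two poles on the imaginary axis goes back to \cite{BKL}. For $g(t)=\bigl((t-i)^2-\frac14\bigr)^{-1}$ the zeros of $m$ are the integers. So $\G(g;\alpha,\beta)$, $\alpha\beta<1$, is not a frame exactly when $\beta$ is an integer or, for some $L\geq1$, the number $L/\alpha-(L-1)\beta$ is an integer not exceeding $2\lfloor\beta\rfloor$. For $N\geq3$ we do not have such a closed formula for the points of the exceptional curves which actually fail.

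\smallskip

The lattice structure is essential for these results. Belov and Semenov \cite{BS2} described the frames of the Poisson kernel with irregular modulations and asked about irregular time shifts. We do not give a full criterion, but we find the sharp sufficient density, and it is twice the one for lattices. Denote by $D^-(M)$ the lower Beurling density of $M\subset\R$.

\begin{theorem}\label{poisson}
Let $g(t)=(t^2+w^2)^{-1}$, $w>0$, and let $M\subset\R$ be uniformly discrete. The system $\{e^{2\pi i\beta lt}g(t-\mu)\}_{l\in\Z,\,\mu\in M}$ is a frame if $D^-(M)>2\beta$. For every $\gamma<2$ there is a periodic set $M$ with $D^-(M)>\gamma\beta$ for which it is not a frame.
\end{theorem}

The idea of looking for a nondegenerate finite block, which then recurs along the matrix of the Gabor system, comes from \cite{BKL}; see also \cite{BK} for compactly supported windows. We construct such blocks for every rational function, with an explicit bound on their size, by sending the phase to infinity along a complex ray. A count of zeros then shows that a block degenerates only for a bounded number of phases. This forces every obstruction to have finite support, and the two ends of the support give the curves (iii).

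\smallskip

{\bf Organization of the paper and notations.} Section \ref{MC} contains the main criterion. Theorems \ref{main} and \ref{irr} and Corollary \ref{structure} are proved in Section \ref{MR}, Theorem \ref{two} in Section \ref{DT}, and Theorem \ref{poisson} in Section \ref{PK}. We write
$$h=1/\alpha,\qquad \delta=\alpha\beta=\beta/h,\qquad \eps=1-\delta,\qquad \lambda_w=-2\pi iw.$$
The relation $U\asymp V$ means that the ratio $U/V$ lies between two positive constants.

\section{Main Criterion}\label{MC}

Let $V$ be the span of the functions $\xi^le^{\lambda_w\xi}$, where $w\in\mathcal W$ and $0\leq l<n_w$. This space has dimension $N$ and is translation invariant. We have $V=V_+\oplus V_-$, where $V_+$ corresponds to the poles in the lower half-plane and $V_-$ to those in the upper half-plane. Functions in $V_\pm$ decay exponentially at $\pm\infty$. By the residue theorem, $\hat g=\varphi_+$ on $(0,\infty)$ and $\hat g=\varphi_-$ on $(-\infty,0)$, where $\varphi_\pm\in V_\pm$ and
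$$\varphi_+(\xi)-\varphi_-(\xi)=m(\xi)=\sum_{w\in\mathcal W}p_w(\xi)e^{\lambda_w\xi},\qquad \deg p_w=n_w-1.$$
By a \emph{version} of $\hat g$ we mean the function $\varphi$ which equals $\hat g$ off the origin and is either right-continuous or left-continuous at the origin.

For $x\in\R$ we call the points $y_j=x+j\beta$ \emph{samples} and consider the matrix
$$\mathcal M(x)=\bigl(\varphi(y_j-kh)\bigr)_{j,k\in\Z}.$$
The systems $\G(g;\alpha,\beta)$ and $\G(\hat g;\beta,\alpha)$ are frames simultaneously. By the Ron--Shen criterion \cite{RS}, this happens if and only if $\|\mathcal M(x)c\|_2\asymp\|c\|_2$ for all $c\in\ell^2(\Z)$ and almost all $x$, with constants independent of $x$. The upper estimate always holds, since $\varphi$ decays exponentially.

The next statement is a variant of the criterion from \cite{GRS}. We include a proof because $\varphi$ may have a jump.

\begin{theorem}\label{criterion}
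The system $\G(g;\alpha,\beta)$ is not a frame if and only if for some version $\varphi$ and some $x\in\R$ the equations
\begin{equation}\label{eq}
\sum_{k\in\Z}c_k\varphi(y_j-kh)=0,\qquad j\in\Z,
\end{equation}
have a nonzero bounded solution $c$.
\end{theorem}

\begin{proof}
For bounded $c$, an integer $l$ and small $\eta>0$ put $c^l_k=c_ke^{-\eta|k-l|}$. Then
\begin{equation}\label{comm}
(\mathcal M(x)c^l)_j=e^{-\eta|y_j/h-l|}(\mathcal M(x)c)_j+R_j,
\end{equation}
where
$$|R_j|\leq\sum_k|\varphi(y_j-kh)|\bigl(e^{\eta|y_j/h-k|}-1\bigr)|c^l_k|.$$
By the Schur test, $\|R\|_p\leq\rho(\eta)\|c^l\|_p$ for $p=2$ and $p=\infty$, where $\rho(\eta)\to0$ as $\eta\to0$, uniformly in $x$ and $l$.

Suppose that the system is a frame. Testing on finitely supported sequences and taking one-sided limits in $x$, we see that $\|\mathcal M(x)c\|_2\geq A\|c\|_2$ for every $x$ and both versions, with some $A>0$. If $c$ is a bounded solution of \eqref{eq}, then \eqref{comm} gives $A\|c^0\|_2\leq\rho(\eta)\|c^0\|_2$. Hence $c=0$.

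Now suppose that \eqref{eq} never has a nonzero bounded solution, and take the right-continuous version. We claim that $\|\mathcal M(x)c\|_\infty\geq A\|c\|_\infty$ for some $A>0$ and all $x$ and $c$. Otherwise there are $x_n$ and $c^{(n)}$ with $\|c^{(n)}\|_\infty=1$ and $\|\mathcal M(x_n)c^{(n)}\|_\infty\to0$. Shifting $k$ and $j$ we arrange that $|c^{(n)}_0|\geq1/2$ and $x_n\in[0,\beta]$. Along a subsequence $c^{(n)}$ converges coordinatewise and $x_n$ converges from one side. The limit is a nonzero bounded solution for one of the two versions, a contradiction.

Choose $\eta$ with $\rho(\eta)\leq A/2$. By \eqref{comm}, for $c\in\ell^2$ we have
$$|c_l|^2\leq\|c^l\|_\infty^2\leq\frac4{A^2}\sum_je^{-2\eta|y_j/h-l|}|(\mathcal M(x)c)_j|^2.$$
Summation over $l$ gives the lower estimate in $\ell^2$, uniformly in $x$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{irr}}\label{MR}

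From now on $\alpha\beta<1$, that is, $\beta<h$.

\subsection{States of a solution}
Let $\Seq$ be the space of all sequences $(v(y_j))_{j\in\Z}$ with $v\in V$. It does not depend on $x$, it is shift invariant, and $\dim\Seq\leq N$. We need two standard facts.

\begin{enumerate}
\item[(S1)] Each $s\in\Seq$ has a unique representation $s(j)=\sum_\mu P_\mu(j)\mu^j$, where $P_\mu$ are polynomials and $\mu$ runs over the distinct numbers among $e^{\lambda_w\beta}$.
\item[(S2)] For $d\geq1$ and $j_0\in\Z$ the sequence $l\mapsto s(j_0+ld)$ satisfies a linear recurrence of order $N$ with nonzero characteristic roots $e^{\lambda_w\beta d}$. So if it has $N$ consecutive zeros, it vanishes identically.
\end{enumerate}

Put $I_k=[kh,(k+1)h)$ for the right-continuous version and $I_k=(kh,(k+1)h]$ for the left-continuous one. Define $k(j)$ by $y_j\in I_{k(j)}$. Since $\beta<h$, the difference $k(j+1)-k(j)$ is $0$ or $1$. For a bounded sequence $c$ define
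$$v_k(y)=\sum_{l\leq k}c_l\varphi_+(y-lh)+\sum_{l>k}c_l\varphi_-(y-lh).$$
Both series converge locally uniformly, so $v_k\in V$. We call $s_k=(v_k(y_j))_j\in\Seq$ the \emph{$k$-th state} of $c$. We have
\begin{equation}\label{step}
s_k(j)-s_{k-1}(j)=c_k\,m(y_j-kh),
\end{equation}
and the equations \eqref{eq} take the form
\begin{equation}\label{eq2}
s_{k(j)}(j)=0,\qquad j\in\Z.
\end{equation}

A solution can be cut at any two vanishing states.

\begin{lemma}\label{cut}
Let $c$ be a bounded solution of \eqref{eq} and let $s_{k_1}=s_{k_2}=0$, $k_1<k_2$. Then the sequence $c'$ which equals $c_k$ for $k_1<k\leq k_2$ and zero otherwise is also a solution.
\end{lemma}

\begin{proof}
Let $s'_k$ be the states of $c'$. By \eqref{step} we have $s'_{k_2}-s'_{k_1}=s_{k_2}-s_{k_1}=0$. The sequence $s'_{k_1}$ comes from a function in $V_-$, so its representation (S1) contains only $\mu$ with $|\mu|>1$. The sequence $s'_{k_2}$ comes from $V_+$ and contains only $\mu$ with $|\mu|<1$. Hence both are zero. By \eqref{step} again, $s_k'=s_k$ for $k_1\leq k\leq k_2$ and $s'_k=0$ for other $k$. So \eqref{eq2} holds for $c'$.
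\end{proof}

Changing $x$ by a multiple of $h$, we may assume that a finitely supported solution starts at the index $0$.

\begin{lemma}\label{ends}
Let $c$ be a solution of \eqref{eq} supported in $[0,L]$, with $c_0c_L\neq0$. Let $u$ be the smallest positive sample and let $Lh+u'$ be the largest sample less than $Lh$. Then $u\in(0,\beta]$ and $u'\in[-\beta,0)$ are zeros of $m$. Moreover:
\begin{enumerate}
\item[(a)] if $L=0$, then all samples are zeros of $m$, and $\beta(w-w')\in\Z$ for two distinct poles;
\item[(b)] if $L\geq1$, then $Lh-J\beta=u-u'$ for an integer $J\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The states $s_k$, $k\geq L$, coincide, and by \eqref{eq2} they vanish at all large $j$. So they are zero by (S2). In the same way $s_k=0$ for $k<0$. Now \eqref{step} gives
$$s_0(j)=c_0\,m(y_j),\qquad s_{L-1}(j)=-c_L\,m(y_j-Lh).$$
If $L=0$, then $s_0=0$, so $m(y_j)=0$ for all $j$. By (S1) this is impossible when the numbers $e^{\lambda_w\beta}$ are pairwise distinct, and (a) follows. If $L\geq1$, then $u\in I_0$ and $Lh+u'\in I_{L-1}$, because $\beta<h$. So $m(u)=m(u')=0$ by \eqref{eq2}. Finally, $Lh+u'$ is a positive sample, so it equals $u+J\beta$ with $J\geq0$.
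\end{proof}

\subsection{Nondegenerate blocks}
Fix positive integers $d,e$ such that
\begin{equation}\label{de}
\Bigl|\frac e\eps-d\Bigr|<\frac1{2N},\qquad\text{and put}\qquad n=\Bigl\lceil\frac{2Ne}\eps\Bigr\rceil.
\end{equation}
By a \emph{pattern} we mean a sequence $\kappa(j)=\lfloor\theta+j\delta\rfloor$, $0\leq j\leq n$, with $\theta\in[0,1)$. As $\theta$ increases, each of $\kappa(1),\dots,\kappa(n)$ jumps at most once. So there are at most $n+1$ patterns. An index $j$, $0\leq j<n$, is \emph{double} if $\kappa(j+1)=\kappa(j)$.

\begin{lemma}\label{progression}
Every pattern has $N$ double indices forming a progression with step $d$.
\end{lemma}

\begin{proof}
Since $j-\kappa(j)=\lceil j\eps-\theta\rceil$, the double indices are the numbers $j_\nu=\lfloor(\nu+\theta)/\eps\rfloor$, $\nu=0,1,\dots$, which are less than $n$. For $0\leq l<2N$ we have $j_{le}<2Ne/\eps\leq n$ and
$$j_{le}=ld+\Bigl\lfloor\frac\theta\eps+l\Bigl(\frac e\eps-d\Bigr)\Bigr\rfloor.$$
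The second term is monotone in $l$, and by \eqref{de} it takes at most two values. So it is constant for $N$ consecutive values of $l$.
\end{proof}

We say that $d$ is \emph{admissible} if $e^{\lambda_w\beta d}=e^{\lambda_{w'}\beta d}$ implies $e^{\lambda_w\beta}=e^{\lambda_{w'}\beta}$ for all poles $w,w'$. We will use Tijdeman's theorem \cite{T}: a nonzero function $\sum_lP_l(z)e^{\omega_lz}$, where $P_l$ are polynomials with $\sum_l(1+\deg P_l)\leq D$ and $|\omega_l|\leq\Omega$, has at most $3(D-1)+4R\Omega$ zeros in any closed disc of radius $R$.

The following lemma is the main step of the proof.

\begin{lemma}\label{block}
Let $d$ be admissible. There is a set $\Xi\subset[0,h]$ with at most
$$B=3(n+1)^N+4\pi Wh(n+1)^2$$
points and the following property. For every $z\in[0,h]\setminus\Xi$ and every pattern $\kappa$ the linear system
\begin{equation}\label{sys}
s(j)+\sum_{k=1}^{\kappa(j)}b_k\,m(z+j\beta-kh)=0,\qquad 0\leq j\leq n,
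\end{equation}
with unknowns $s\in\Seq$ and $b_1,\dots,b_{\kappa(n)}\in\mathbb C$, has only the trivial solution.
\end{lemma}

\begin{proof}
Fix a pattern and a basis of $\Seq$, and regard $z$ as a free complex variable. We first show that some maximal minor of \eqref{sys} is not identically zero.

Choose a pole $w_0$ of the largest modulus and put $\lambda=\lambda_{w_0}$, $\mu_0=e^{\lambda\beta}$. For all other poles we have $\operatorname{Re}(\lambda_w\bar\lambda)<|\lambda|^2$. Hence, as $z\to\infty$ along the ray $\{t\bar\lambda:t>0\}$,
$$\frac{m(z+y)}{p_{w_0}(z)e^{\lambda z}}\to e^{\lambda y}\qquad\text{for each fixed } y.$$
Divide the columns corresponding to $b_k$ by $p_{w_0}(z)e^{\lambda z}$ and pass to the limit. We obtain the system
\begin{equation}\label{limit}
s(j)+\mu_0^{\,j}\sum_{k=1}^{\kappa(j)}b_ke^{-\lambda kh}=0,\qquad0\leq j\leq n.
\end{equation}
Let $(s,b)$ be a solution of \eqref{limit}. The sequence $r(j)=s(j+1)-\mu_0s(j)$ belongs to $\Seq$ and vanishes at every double index. By Lemma \ref{progression} and (S2), it vanishes on a whole progression $j_0+d\Z$. Writing $r(j)=\sum_\mu P_\mu(j)\mu^j$, we get
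$$\sum_\mu\mu^{j_0}P_\mu(j_0+ld)\,(\mu^d)^l=0,\qquad l\in\Z.$$
The numbers $\mu^d$ are pairwise distinct, since $d$ is admissible. So all $P_\mu$ vanish, and $s(j)=s(0)\mu_0^{\,j}$. The equation with $j=0$ gives $s(0)=0$, hence $s=0$. Since $\kappa$ takes all the values $0,1,\dots,\kappa(n)$, we also get $b=0$. Thus the columns of \eqref{limit} are linearly independent, and therefore \eqref{sys} has a maximal minor $\Delta(z)\not\equiv0$.

Now we count the zeros of $\Delta$. The columns corresponding to $s$ do not depend on $z$. The entries of the other $\kappa(n)\leq n$ columns, as functions of $z$, belong to $V$. So $\Delta$ lies in the span of the products of $\kappa(n)$ functions from $V$. This span is translation invariant, has dimension at most $(n+1)^{N-1}$, and its exponents have modulus at most $2\pi Wn$. Hence Tijdeman's theorem applies with $D=(n+1)^{N-1}$, $\Omega=2\pi Wn$ and $R=h/2$. It shows that $\Delta$ has at most $3(n+1)^{N-1}+4\pi Whn$ zeros on $[0,h]$. Let $\Xi$ be the union of these sets of zeros over all patterns.
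\end{proof}

\begin{lemma}\label{reduce}
Let $d$ be admissible, and let $\delta$ be irrational or have denominator greater than $B$ in lowest terms. If \eqref{eq} has a nonzero bounded solution, then it has a nonzero solution supported on at most $2B+1$ consecutive indices.
\end{lemma}

\begin{proof}
Let $c$ be a bounded solution with $c_{k_0}\neq0$. Define the \emph{phase} of an index $j_0$ as $z=y_{j_0}-k(j_0)h\in[0,h]$. The sequence $\kappa(j)=k(j_0+j)-k(j_0)$, $0\leq j\leq n$, is a pattern: take $\theta=z/h$ for the right-continuous version, and $\theta$ slightly less than $z/h$ for the left-continuous one. By \eqref{step} and \eqref{eq2}, the system \eqref{sys} is solved by
$$s(j)=s_{k(j_0)}(j_0+j),\qquad b_k=c_{k(j_0)+k}.$$
So $s_{k(j_0)}=0$ whenever the phase of $j_0$ is not in $\Xi$.

Two indices $j,j'$ can have the same phase only if $(j-j')\delta\in\Z$. Hence any $\lfloor B\rfloor+1$ consecutive indices have distinct phases, and one of these phases is not in $\Xi$. Choose such an index $j_1$ among the $\lfloor B\rfloor+1$ largest indices with $k(j)<k_0$, and such an index $j_2$ among the $\lfloor B\rfloor+1$ smallest indices with $k(j)\geq k_0$. Then
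$$s_{k(j_1)}=s_{k(j_2)}=0,\qquad k(j_1)<k_0\leq k(j_2),\qquad k(j_2)-k(j_1)\leq j_2-j_1\leq2B+1.$$
It remains to apply Lemma \ref{cut}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Dirichlet's theorem we can satisfy \eqref{de} with $e\leq2N$. Then
$$1\leq d\leq\frac{2N}\eps+1\leq Q,\qquad n+1\leq\frac{6N^2}\eps,\qquad 2B\leq2\Bigl(3+\frac{4\pi W}\alpha\Bigr)\Bigl(\frac{6N^2}\eps\Bigr)^N\leq Q.$$
Assume that the system is not a frame and that (i) and (ii) fail. Since (ii) fails, the numbers $e^{\lambda_w\beta d}$ are pairwise distinct, so $d$ is admissible. Since (i) fails, Lemma \ref{reduce} applies. Together with Theorem \ref{criterion} it gives a solution supported in $[0,L]$, with $c_0c_L\neq0$ and $L\leq Q$. The case $L=0$ is impossible by Lemma \ref{ends}(a), since (ii) fails for $d=1$. So (iii) holds by Lemma \ref{ends}(b). \qed

\subsection{Proof of Theorem \ref{irr}}
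A relation \eqref{finite} excludes the frame property by Theorem \ref{criterion}. If (i) and (ii) fail, the converse has just been proved, and with $L\leq Q$.

Let $\delta$ be irrational, with no other assumptions. Let $R\geq1$ be a common multiple of the orders of those ratios $e^{(\lambda_w-\lambda_{w'})\beta}$ which are roots of unity. Every $d\equiv1\pmod R$ is admissible. Since $\eps$ is irrational, for some positive $d\equiv1\pmod R$ there is an integer $e$ with $|d\eps-e|<\eps/(2N)$. Then $e\geq1$ and \eqref{de} holds. So Theorem \ref{criterion} and Lemma \ref{reduce} give \eqref{finite} whenever the system is not a frame.

Finally, by Lemma \ref{ends} a relation \eqref{finite} produces zeros of $m$ both in $(0,\beta]$ and in $[-\beta,0)$. \qed

\subsection{Proof of Corollary \ref{structure}}
On $K$ the quantity $Q$ is bounded by an integer $Q_0$. The function $m$ has finitely many zeros on a bounded interval, and $J<L/\delta$ in (iii). So $K\setminus\F_g$ is covered by finitely many curves (i)--(iii). This proves the first statement.

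Let $K'$ be the set $K$ without the lines (ii) with $d\leq Q_0$. Such lines exist only if two poles have the same imaginary part. We use the fact that a bounded semianalytic set has finitely many connected components \cite[Section 2]{BM}. Each of our curves is homeomorphic to an interval. So it suffices to show that the part of $K'\setminus\F_g$ on each curve is, up to finitely many points, a projection of a bounded semianalytic set.

Consider a hyperbola $\alpha\beta=p/q$, with $p,q$ coprime. Then $q\beta=ph$ and $\beta\Z+h\Z=(h/q)\Z$, so it is enough to consider $0<x<h/q$. The matrix $\mathcal M(x)$ is block Toeplitz with the Zibulski--Zeevi symbol \cite{ZZ}
$$Z(x,\zeta,h)=\Bigl(\sum_{l\in\Z}\varphi(y_j-kh+lph)\,\zeta^l\Bigr)_{0\leq j<q,\ 0\leq k<p},\qquad|\zeta|=1.$$
For these $x$ no argument of $\varphi$ vanishes. So $Z$ extends to a real-analytic function near the set $\{0\leq x\leq h/q,\ |\zeta|=1\}$. The frame property fails if and only if this extension has rank less than $p$ at some point of this set. This is a semianalytic condition.

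Now consider a curve (iii). It meets each hyperbola in at most one point, so we may discard the points where $\alpha\beta$ has denominator at most $Q_0$. At its other points in $K'$ the system is not a frame if and only if \eqref{finite} holds for some version, some $x\in[0,\beta]$ and some unit vector $(c_0,\dots,c_{Q_0})$. By (S2) it is enough to impose \eqref{finite} for $j$ in a fixed finite range. This condition on $(\alpha,\beta,x,c)$ is again semianalytic. \qed

\section{Functions of degree two}\label{DT}

Here we prove Theorem \ref{two}. For a double pole $m(\xi)=(A_1+A_2\xi)e^{\lambda\xi}$ has at most one zero. For two simple poles $w,w'$ the zeros of $m$ form a progression with step $1/(w-w')$. So, if $m$ has two real zeros, then $w-w'$ is real and all the zeros are real. They form a progression $u_0+b\Z$ with $b=1/|w-w'|$, and $m(\cdot-b)$ is proportional to $m$.

\smallskip

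{\bf Necessity.} Assume that the system is not a frame, and let $c$ be a nonzero bounded solution of \eqref{eq}. If $I_k$ contains two samples, then $s_k=0$ by \eqref{eq2} and (S2), because $N=2$. Since $\beta<h$, such $k$ are unbounded in both directions. By Lemma \ref{cut} there is a nonzero finitely supported solution. We take one with the shortest support $[0,L]$. By Lemma \ref{ends} the function $m$ has two real zeros $u,u'$. This proves the first assertion of the theorem.

If $L=0$, then $\beta\in b\Z$ by Lemma \ref{ends}(a). Let $L\geq1$. By minimality and Lemma \ref{cut}, we have $s_k\neq0$ for $0\leq k<L$. So each of the intervals $I_0,\dots,I_{L-1}$ contains exactly one sample. Hence $J=L-1$ in Lemma \ref{ends}(b). If $(u,u')=(\beta,-\beta)$, then both $0$ and $Lh$ are samples. In this case $I_0$ (for the right-continuous version) or $I_{L-1}$ (for the left-continuous one) contains two samples, which is impossible.

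\smallskip

{\bf Sufficiency.} Both poles lie in the same half-plane, so one of $\varphi_\pm$ is zero and the other is $\pm m$. If $\beta\in b\Z$, then $\varphi$ vanishes on $u_0+\beta\Z$, and we have a solution of \eqref{eq} with one term.

Now let $Lh-(L-1)\beta=u-u'$ and take $x=u$. For $0\leq j\leq L-1$ the numbers $y_j-jh$ decrease from $u<h$ to $h+u'>0$, so $k(j)=j$. Next, $y_{-1}\leq0$ and $y_L\geq Lh$, and at most one of these inequalities is an equality. So we can choose a version for which $k(-1)<0$ and $k(L)\geq L$.

We look for a nonzero vector $(c_0,\dots,c_L)$ such that
$$\sum_{k=0}^Lc_k\,m(\cdot-kh)\equiv0$$
and \eqref{eq} holds for $1\leq j\leq L-2$. For $L\geq2$ these are $2+(L-2)$ linear conditions on $L+1$ unknowns. For $L=1$ we have $h=u-u'\in b\Z$, so there is just one condition on two unknowns. In both cases such a vector exists. For it we have $v_k=0$ when $k<0$ or $k\geq L$. Moreover, $v_0=c_0m$ vanishes at $y_0=u$, and $v_{L-1}=-c_Lm(\cdot-Lh)$ vanishes at $y_{L-1}=Lh+u'$. So \eqref{eq2} holds for all $j$, and the system is not a frame by Theorem \ref{criterion}. \qed

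\section{Poisson kernel}\label{PK}

Here we prove Theorem \ref{poisson}. After a dilation, which only changes $w$ and $M$, we may assume that $\beta=1$. It is convenient to normalize the window as $P(t)=w/(\pi(t^2+w^2))$. For a sequence $c$ put $F_c(t)=\sum_kc_kP(t-k)$. By the semi-regular form of the Ron--Shen criterion (see \cite{GRS}), the system is a frame if and only if
\begin{equation}\label{samp}
\sum_{\mu\in M}|F_c(x+\mu)|^2\asymp\|c\|_2^2,\qquad c\in\ell^2(\Z),
\end{equation}
uniformly for almost all $x$. By continuity, \eqref{samp} then holds for all $x$.

\smallskip

{\bf Case $D^-(M)>2$.} Since $\hat P(\xi)=e^{-2\pi w|\xi|}$, we have $\|F_c\|_2\asymp\|c\|_2$. The function
$$E(t)=(\cosh2\pi w-\cos2\pi t)F_c(t)$$
has no poles and belongs to the Paley--Wiener space with spectrum in $[-1,1]$. Also $|E|\asymp|F_c|$ on $\R$. By Beurling's theorem \cite{Seip}, every uniformly discrete set with $D^->2$ is sampling for this space. Applying it to $E(x+\cdot)$ we get \eqref{samp}.

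\smallskip

{\bf Sharpness.} The function $\Theta(t)=\sum_kP(t-k)$ is $1$-periodic, and
$$\Theta(0)=\coth\pi w>1>\tanh\pi w=\Theta(1/2).$$
Fix a small $\eta>0$ and a real continuous $1$-periodic function $A$ which equals $1/\sin^2\pi u$ for $u\in[\eta,1-\eta]$. For a large integer $L$ define the $L$-periodic sequence
$$c_k=A(k/L)-\frac{L^2}{\pi w}\,\chi_{L\Z}(k).$$
Let $L\to\infty$. Uniformly for $t/L\in[\eta,1-\eta]$ we have $\sum_kA(k/L)P(t-k)=A(t/L)\Theta(t)+o(1)$, because $A$ is uniformly continuous. On the same range,
$$\frac{L^2}{\pi w}\sum_lP(t-lL)=\frac1{\pi^2}\sum_l\frac1{(t/L-l)^2+(w/L)^2}=\frac1{\sin^2(\pi t/L)}+o(1).$$
Hence
$$F_c(t)=\frac{\Theta(t)-1}{\sin^2(\pi t/L)}+o(1).$$
For large $L$ the sign of $F_c$ therefore alternates along the points of $\frac12\Z\cap[\eta L,(1-\eta)L]$. Let $M$ be the set of real zeros of $F_c$. Since $F_c$ is nonzero, real-analytic and $L$-periodic, $M$ is periodic and uniformly discrete. Its density is at least $2(1-2\eta)-2/L$, which exceeds $\gamma$ for small $\eta$ and large $L$.

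Let $c^R$ be the restriction of $c$ to $[-R,R]$. Since $F_c$ vanishes on $M$, we have
$$|F_{c^R}(\mu)|\leq\frac{C}{1+\bigl||\mu|-R\bigr|},\qquad\mu\in M,$$
with $C$ independent of $R$. So the left-hand side of \eqref{samp} for $c^R$ and $x=0$ stays bounded as $R\to\infty$, while $\|c^R\|_2\to\infty$. Thus the system is not a frame. \qed

\begin{thebibliography}{99999}

\bibitem{BK} Y.~Belov, A.~Kulikov, \emph{Frames for compactly supported functions with irrational density}, arXiv:2512.04594.

\bibitem{BKL} Y.~Belov, A.~Kulikov, Y.~Lyubarskii, \emph{Gabor frames for rational functions}, Invent. Math., 231:431--466 (2023).

\bibitem{BS1} Y.~Belov, A.~V.~Semenov, \emph{Frame set for shifted sinc-function}, arXiv preprint (2023).

\bibitem{BS2} Y.~Belov, A.~V.~Semenov, \emph{Irregular Gabor frames for the Poisson kernel}, arXiv:2610.30037.

\bibitem{BM} E.~Bierstone, P.~Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES, 67:5--42 (1988).

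\bibitem{DS} X.~Dai, Q.~Sun, \emph{The $abc$-problem for Gabor systems}, Mem. Amer. Math. Soc., 244, no.~1152 (2016).

\bibitem{PGLST} J.~de Dios Pont, K.~Gr\"ochenig, L.~Liehr, I.~Shafkulovska, M.~A.~Taylor, \emph{Gabor frames of totally positive functions: a complete characterization}, arXiv:2608.04992.

\bibitem{FP} M.~Faulhuber, P.~Petersen, \emph{The frame set of the first Hermite function}, arXiv:2609.02610.

\bibitem{Gh1} R.~Ghosh, \emph{Gabor frames for a rational window with symmetric poles}, arXiv:2608.10568.

\bibitem{Gh2} R.~Ghosh, \emph{Gabor frame regions and non-frame obstructions for an even rational window}, arXiv:2609.19232.

\bibitem{Gro} K.~Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, Boston, 2001.

\bibitem{GRS} K.~Gr\"ochenig, J.~L.~Romero, J.~St\"ockler, \emph{Sampling theorems for shift-invariant spaces, Gabor frames, and totally positive functions}, Invent. Math., 211:1119--1148 (2018).

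\bibitem{GS} K.~Gr\"ochenig, J.~St\"ockler, \emph{Gabor frames and totally positive functions}, Duke Math. J., 162:1003--1031 (2013).

\bibitem{Jans2} A.~J.~E.~M.~Janssen, \emph{Some Weyl--Heisenberg frame bound calculations}, Indag. Math., 7:165--182 (1996).

\bibitem{Jans3} A.~J.~E.~M.~Janssen, \emph{On generating tight Gabor frames at critical density}, J. Fourier Anal. Appl., 9:175--214 (2003).

\bibitem{Lem} J.~Lemvig, \emph{On the Gabor frame set of polynomial-Gaussian windows}, arXiv:2611.05337.

\bibitem{L} Yu.~Lyubarskii, \emph{Frames in the Bargmann space of entire functions}, in: Entire and Subharmonic Functions, Adv. Soviet Math., vol.~11, Amer. Math. Soc., 1992, pp.~167--180.

\bibitem{LN} Yu.~Lyubarskii, P.~G.~Nes, \emph{Gabor frames with rational density}, Appl. Comput. Harmon. Anal., 34:488--494 (2013).

\bibitem{RS} A.~Ron, Z.~Shen, \emph{Weyl--Heisenberg frames and Riesz bases in $L_2(\R^d)$}, Duke Math. J., 89:237--282 (1997).

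\bibitem{S} K.~Seip, \emph{Density theorems for sampling and interpolation in the Bargmann--Fock space. I}, J. Reine Angew. Math., 429:91--106 (1992).

\bibitem{Seip} K.~Seip, \emph{Interpolation and Sampling in Spaces of Analytic Functions}, Univ. Lecture Ser., vol.~33, Amer. Math. Soc., 2004.

\bibitem{SW} K.~Seip, R.~Wallst\'en, \emph{Density theorems for sampling and interpolation in the Bargmann--Fock space. II}, J. Reine Angew. Math., 429:107--113 (1992).

\bibitem{T} R.~Tijdeman, \emph{On the number of zeros of general exponential polynomials}, Indag. Math., 33:1--7 (1971).

\bibitem{ZZ} M.~Zibulski, Y.~Y.~Zeevi, \emph{Analysis of multiwindow Gabor-type schemes by frame methods}, Appl. Comput. Harmon. Anal., 4:188--221 (1997).

\end{thebibliography}

\end{document}
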